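\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\A}{\mathrm{A}}
\newcommand{\PM}{\mathrm{PM}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title[Averaging and the dichotomy problem]
{Averaging over fibres and the dichotomy problem for restrictions of Fourier algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer two questions about the restriction $\A(E)$ of a Fourier algebra to a compact set $E$ for which $\A(E)\neq\cC(E)$. (1) Must every function which operates on $\A(E)$ be analytic? Katznelson's dichotomy conjecture predicts that it must. (2) How slowly can $\|e^{itf}\|_{\A(E)}$ grow with $t$, uniformly over real $f$ in the unit ball?

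We show that the conjecture for compact sets fails on the circle, and indeed in every non-discrete locally compact group. Each such group contains a compact set $E$ which is not a Helson set, although every function with a H\"older continuous derivative operates on $\A(E)$. For this set the growth in (2) is linear, which is the least possible. The set is built by an iterated averaging over fibres which vary with the base point.
\end{abstract}

\maketitle

Katznelson \cite{katz1} proved that only analytic functions operate on the Fourier algebra $\A(\T)$, and the result was extended to non-discrete abelian groups in \cite{hkkr}. It is natural to ask what happens for the algebra $\A(E)$ of restrictions to a compact set $E$. If $E$ is a Helson set, so that $\A(E)=\cC(E)$, then all continuous functions operate. The \emph{dichotomy conjecture}, due to Katznelson, asserts that in every other case only analytic functions do; see \cite{kahane,grahamm} for accounts of the problem. In Section \ref{sec:calculus} we show that this is false. Every non-discrete locally compact group, in particular $\T$, contains a compact non-Helson set $E$ such that all functions of class $C^{1,\alpha}$, $\alpha>0$, operate on $\A(E)$, and
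\[
\|e^{if}\|_{\A(E)}\leq C\bigl(1+\norm{f}_{\A(E)}\bigr)\quad\text{for all real }f\in\A(E).
\]
No non-Helson set admits a sublinear bound of this kind.

The earlier results on restriction algebras support the conjecture. Only analytic functions operate if $E$ has enough arithmetic structure, for instance if it contains the sum of two perfect sets; see \cite{kahanek,varopoulos,salingerv}. Katznelson and Malliavin \cite{katzm} verified the conjecture almost surely in a class of random sets. On the other hand, Zafran \cite{zafran} disproved the corresponding statement for homogeneous Banach algebras lying between $\A(\T)$ and $\cC(\T)$, and Pisier \cite{pisier} found such an algebra on which all Lipschitz functions operate. These are the closest predecessors of our result. They do not settle the problem for $\A(E)$, whose unit ball is the closed absolutely convex hull of a group of characters. To our knowledge, no non-Helson set was known on whose restriction algebra all $C^\infty$ functions operate.

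Our method resembles the one used by Forrest, Samei and Spronk \cite{fss}. They lift functions from a coset space to a group, and return by an averaging map $\Gamma$ which is a module map over the lifted functions. Applied to a Fourier algebra, this produces a new algebra whose norm is a sum of Hilbertian norms weighted by dimensions, and the procedure can be iterated. We average over fibres which depend on the base point. This allows us to make a prescribed function on the base equal, after lifting, to a function of small norm in the Fourier algebra. In Section \ref{sec:averaging} we find a Hilbertian estimate, weighted by the rank of the spectrum, which survives our averaging map with no loss. In Section \ref{sec:set} we iterate. We obtain a non-Helson set on which every bounded multi-affine function of the real parts of $r$ characters has norm $O(\sqrt r)$, whereas on the whole group this norm can be exponential in $r$. The symbolic calculus follows from this estimate.

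Two ingredients are borrowed. Forcing an average of high frequency terms to imitate a given function is Kaufman's device \cite{kaufman}, from his proof of K\"orner's theorem on Helson sets of multiplicity \cite{korner}. It was combined with Riesz products by Lev and Olevskii \cite{levo}. In those papers it serves to produce Helson sets, which is the outcome we have to prevent. The telescoping of Bernstein polynomials in Section \ref{sec:calculus} follows Nacu and Peres \cite{nacup}, and we combine it with Maurey's method of sampling a convex combination.

The conjecture has a companion for subsets of discrete groups, with Sidon sets in place of Helson sets. We do not settle that problem.

\subsection{Background and notation}

For a locally compact group $G$ we let $\A(G)$ be the Fourier algebra of Eymard \cite{eymard}. If $E\subset G$ is compact, $\A(E)=\A(G)|_E$ carries the quotient norm. Conjugation is isometric, so a real element of $\A(E)$ has real extensions of almost the same norm. A function $F$ on an interval \emph{operates} on $\A(E)$ if $F\circ f\in\A(E)$ for each $f\in\A(E)$ with values in that interval.

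Let $X$ be a compact abelian group. Integrals and $L^p$-norms refer to the normalised Haar measure. We write the dual group $\widehat X$ additively when forming sums of frequencies, and put
\[
\norm{g}_\A=\sum_{\chi\in\widehat X}|\hat g(\chi)|,\qquad
\norm{w}_\PM=\sup_{\chi\in\widehat X}|\hat w(\chi)|.
\]
Thus $|\int gw|\leq\norm{g}_\A\norm{w}_\PM$. A \emph{polynomial} is a trigonometric polynomial, and its \emph{spectrum} is the support of its Fourier transform. A \emph{density} is a continuous function $w\geq0$ with $\int w=1$. Supports are always closed. If $E\subset X$ is a Helson set, the open mapping theorem gives a constant $C$ with $\norm{\mu}\leq C\norm{\mu}_\PM$ for all measures $\mu$ on $E$. Our reference for abelian harmonic analysis is \cite{rudin}.

\section{Averaging over variable fibres}\label{sec:averaging}

\subsection{The groups and their fibres}\label{ssec:groups}
Until Section \ref{ssec:general}, $G$ is an infinite compact metrisable abelian group of one of the kinds below. We attach to it a ring $R$, a compact abelian group $K$ and a polynomial $\varphi$ on $K$.

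\medskip
{\bf (a)} $\widehat G$ is not of bounded exponent. We let $R=\Z$, $K=\T$ and $\varphi(z)=\re z$. This includes $G=\T$.

{\bf (b)} $G=(\Z/p\Z)^{\mathbb N}$ for a prime $p$. We let $R=\Z/p\Z$. If $p$ is odd, $K$ is the group of $p$th roots of unity and $\varphi(z)=\re z$. If $p=2$, then $K=\{\pm1\}^2$ and $\varphi(z_1,z_2)=(z_1+z_2+z_1z_2)/3$.

\medskip
In all cases $\varphi$ is real and
\[
\int\varphi=0,\qquad\norm{\varphi}_\A=1,\qquad c:=\int\varphi^2\in\{1/2,1/3\}.
\]
The letter $X$ will denote a group $G\times K^m$ with $m\geq0$. We identify functions on $G$ with their lifts to $X$. Note that $\widehat X$ is an $R$-module, and that $\widehat K$ and all subgroups of $R^k$ are free $R$-modules. Ranks are taken over $R$.

Let $Q_k=\{-1,0,1\}^k$, regarded as a subset of $R^k$. An \emph{atom of order} $r\geq1$ on $X$ is a polynomial $a$ with $\norm{a}_\infty\leq1$ whose spectrum is contained in
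\[
\{e_1\chi_1+\dots+e_r\chi_r:e\in Q_r\}
\]
for some $\chi_1,\dots,\chi_r\in\widehat X$. The real and imaginary parts of an atom are atoms of the same order.

For $k\geq1$ and $0\leq d\leq k$, we let $\cT_X(d,k)$ consist of the polynomials whose spectrum lies in a set $\theta(\Lambda)$, where
\begin{align*}
&\bullet\ \Lambda\subset Q_k\text{ generates a subgroup }\langle\Lambda\rangle\text{ of rank at most }d,\text{ and}\\
&\bullet\ \theta:\langle\Lambda\rangle\to\widehat X\text{ is a homomorphism.}
\end{align*}
Every character belongs to $\cT_X(1,1)$.

\subsection{Admissible pairs}\label{ssec:admissible}
Let $w$ be a density on $X$ and let $U$ be a continuous function on $X$ with $|U|=1$. For an integer $n\geq1$ and $0<\eps<1$, we call $(w,U)$ \emph{$(n,\eps)$-admissible} if
\begin{equation}\label{eq:adm}
\Bigl|\int gUw\Bigr|^2\leq\frac{d+k}{n}\int|g|^2\bigl(w+\eps2^{d-2k}\bigr)
\end{equation}
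for all $k\geq1$, $0\leq d\leq k$ and $g\in\cT_X(d,k)$. We call the pair \emph{$n$-admissible} if this holds for some $\eps\in(0,1)$. Taking $g$ to be a character, we see that an $n$-admissible pair satisfies
\begin{equation}\label{eq:small}
\norm{Uw}_\PM\leq\sqrt{3/n}.
\end{equation}
Only \eqref{eq:small} is needed in the end, but it is \eqref{eq:adm} which can be carried through an induction.

If $d+k\geq n$, then \eqref{eq:adm} follows from the Cauchy--Schwarz inequality. Hence it suffices to check it when $d+k<n$ and $\norm{g}_2=1$. We call such $g$ \emph{test polynomials}. A test polynomial has at most $3^n$ terms, so
\begin{equation}\label{eq:test}
\norm{g}_\infty^2\leq\norm{g}_\A^2\leq3^n.
\end{equation}
Moreover, for a test polynomial, replacing $\eps$ by $(1+\eps)/2$ increases the right side of \eqref{eq:adm} by at least
\begin{equation}\label{eq:slack}
s(n,\eps)=\frac{1-\eps}{2n4^n}.
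\end{equation}

\begin{lemma}\label{lem:perturb}
{\bf (i)} If $\norm{Uw}_\PM^2\leq(2n12^n)^{-1}$, then $(w,U)$ is $n$-admissible.

{\bf (ii)} Suppose $(w,U)$ is $(n,\eps)$-admissible, and $w'$ is a density for which $\norm{w'-w}_\PM$ and $\norm{U(w'-w)}_\PM$ are at most $3^{-n-1}s(n,\eps)$. Then $(w',U)$ is $n$-admissible.
\end{lemma}

It will matter that the tolerance in (ii) does not depend on $X$.

\begin{proof}
{\bf (i)} For a test polynomial, the left side of \eqref{eq:adm} is at most $(2n4^n)^{-1}$ by \eqref{eq:test}. Thus we may take $\eps=1/2$.

{\bf (ii)} Let $\delta=3^{-n-1}s(n,\eps)$. By \eqref{eq:test}, replacing $w$ by $w'$ changes the left side of \eqref{eq:adm} by at most $2\cdot3^n\delta$, and the right side by at most $3^n\delta$. These add up to $s(n,\eps)$.
\end{proof}

\subsection{The averaging map}
Let $b$ be a real polynomial on $X$ with $|b|\leq1/4$. We define
\[
\Gamma:\cC(X\times K)\to\cC(X),\qquad
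\Gamma g(x)=\int_Kg(x,z)\bigl(1+b(x)\varphi(z)\bigr)\,dz.
\]
Like its counterpart in \cite{fss}, this map satisfies $\Gamma1=1$ and $\Gamma(gf)=\Gamma(g)f$ for $f\in\cC(X)$. It sends the function $\varphi(z)$, of norm one, to $cb$, whose norm in $\A(X)$ may be very large. Nevertheless we have the following.

\begin{theorem}\label{theo:average}
Let $a$ be a real atom of order $r$ on $X$, and let $b=a/(4\sqrt r)$. If $(w,U)$ is $(n,\eps)$-admissible on $X$ and
\[
w'(x,z)=w(x)\bigl(1+b(x)\varphi(z)\bigr),
\]
then $(w',U)$ is $(n,\eps)$-admissible on $X\times K$.
\end{theorem}

The proof writes $\Gamma g$ as a convex combination of two polynomials. The first has smaller rank than $g$. The second has larger rank, but its weight is small.

\begin{proof}
Let $g\in\cT_{X\times K}(d,k)$, with associated set $\Lambda$ and homomorphism $\theta=(\theta_X,\theta_K)$. If $\theta_K=0$, then $g$ does not depend on $z$, and \eqref{eq:adm} for $w'$ is the same as for $w$. Suppose then that $\theta_K\neq0$. Put $\alpha=1/(4r)$ and
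\[
g_0=\int_Kg(\cdot,z)\,dz,\qquad g_1=\int_Kg(\cdot,z)\varphi(z)\,dz,\qquad
h=g_0+\alpha^{-1}bg_1.
\]
We have
\begin{equation}\label{eq:convex}
\Gamma g=g_0+bg_1=(1-\alpha)g_0+\alpha h.
\end{equation}

Since $\widehat K$ is a free $R$-module, $\ker\theta_K$ has rank at most $d-1$. The spectrum of $g_0$ lies in $\theta_X(\Lambda\cap\ker\theta_K)$, and that of $g_1$ lies in $\theta_X(\Lambda)$. If $\chi_1,\dots,\chi_r$ are the characters associated with $a$, then the spectrum of $h$ lies in the image of $\Lambda\times Q_r$ under the homomorphism $(\lambda,e)\mapsto\theta_X(\lambda)+\sum e_i\chi_i$ on $\langle\Lambda\rangle\times R^r$. Thus
\begin{equation}\label{eq:classes}
g_0\in\cT_X(d-1,k)\quad\text{and}\quad h\in\cT_X(d+r,k+r).
\end{equation}

Next we compare second moments, pointwise on $X$. Let
\[
V=\int_K|g-g_0|^2dz,\qquad S=(1-\alpha)|g_0|^2+\alpha|h|^2.
\]
As $\int\varphi=0$ and $|\varphi|\leq1$, we have $|g_1|^2\leq V$. Since $b^2/\alpha\leq1/4$,
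\[
S=|\Gamma g|^2+(\alpha^{-1}-1)b^2|g_1|^2\leq|\Gamma g|^2+V/4.
\]
On the other hand, $1+b\varphi\geq3/4$, so
\[
\Gamma(|g|^2)=|\Gamma g|^2+\int_K|g-\Gamma g|^2(1+b\varphi)\,dz\geq|\Gamma g|^2+3V/4.
\]
We also have $|\Gamma g|^2\leq2|g_0|^2+V/8$ and $\int_K|g|^2dz=|g_0|^2+V$. Hence
\begin{equation}\label{eq:moments}
S\leq\Gamma(|g|^2)\quad\text{and}\quad S\leq2\int_K|g|^2dz.
\end{equation}

Let $W=w+\eps2^{d-2k-1}$. For both classes in \eqref{eq:classes}, the weight inside the integral in \eqref{eq:adm} is at most $W$. Since $\int gUw'=\int\Gamma(g)Uw$, it follows from \eqref{eq:convex} that
\begin{align*}
\Bigl|\int gUw'\Bigr|
\leq{}&(1-\alpha)\Bigl(\frac{d+k-1}{n}\int|g_0|^2W\Bigr)^{1/2}\\
&+\alpha\Bigl(\frac{d+k+2r}{n}\int|h|^2W\Bigr)^{1/2}.
\end{align*}
Now
\[
(1-\alpha)(d+k-1)+\alpha(d+k+2r)=d+k+\alpha-\tfrac12\leq d+k.
\]
Therefore the Cauchy--Schwarz inequality and \eqref{eq:moments} give
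\[
\Bigl|\int gUw'\Bigr|^2\leq\frac{d+k}{n}\int_XSW
\leq\frac{d+k}{n}\int_{X\times K}|g|^2\bigl(w'+\eps2^{d-2k}\bigr).\qedhere
\]
\end{proof}

\subsection{Descent to $G$}
A continuous homomorphism $\tau:G\to K^m$ gives an embedding
\[
\iota:G\to X=G\times K^m,\qquad\iota(x)=(x,\tau(x)),
\]
with dual map $\iota^*:\widehat X\to\widehat G$. We can choose $\tau$ so that $\iota^*$ is injective on any given finite set.

Indeed, in case (b) we embed $\widehat K^m$ in a complement of a suitable finite dimensional subspace of $\widehat G$. In case (a) we choose the coordinates of $\tau$ successively. For this we need, given a finite set $\Phi\subset\widehat G$ and an integer $H$, a character $\gamma$ with $j\gamma\notin\Phi$ for $1\leq|j|\leq H$. A large multiple of an element of infinite order will do. If $\widehat G$ is a torsion group, any element of sufficiently large order will do.

\begin{proposition}\label{prop:descent}
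Let $w$ be a density on $X=G\times K^m$, and suppose that $(w,U_n)$ is $n$-admissible for each $n$ in a finite set. Then $\tau$ can be chosen so that $\int_Gw\circ\iota>0$ and, with
\[
v=\frac{w\circ\iota}{\int_Gw\circ\iota},
\]
each pair $(v,U_n\circ\iota)$ is $n$-admissible on $G$.
\end{proposition}

\begin{proof}
We show that, for a single $(n,\eps)$-admissible pair $(w,U)$, the conclusion holds whenever $\iota^*$ is injective on a certain finite set. The union of these sets then serves for all the pairs.

Let $M=3^n$. There are finitely many sets $\Lambda\subset Q_k$ with $k<n$. Hence there is an integer $\ell\geq3$ such that, for each of them, the group of relations
\[
\Bigl\{(n_\lambda)\in\Z^\Lambda:\sum n_\lambda\lambda=0\Bigr\}
\]
is generated by relations with $\sum|n_\lambda|\leq\ell$. Let $0<\delta<1/4$. Choose polynomials $w_0$ and $w_1$, with $w_0$ real, such that
\[
\norm{w-w_0}_\infty<\delta,\qquad\norm{Uw-w_1}_\infty<\delta.
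\]
Let $\Omega$ be a finite symmetric set containing $0$ and both spectra, and write $j\Omega$ for the sum of $j$ copies of $\Omega$. Suppose that $\iota^*$ is injective on $\ell M\Omega$. Then
\begin{equation}\label{eq:integrals}
\int_GP\circ\iota=\int_XP\quad\text{if $P$ has spectrum in }(2M+1)\Omega.
\end{equation}
In particular $|\int_Gw\circ\iota-1|\leq2\delta$.

Let $g\in\cT_G(d,k)$ be a test polynomial, with associated $\Lambda$ and $\theta$. Shrinking $\Lambda$, we may assume that $\theta$ is injective on $\Lambda$. Form a graph on $\theta(\Lambda)\cup\{0\}$ by joining points whose difference lies in $\iota^*(\Omega)$. Let $\Lambda_0$ consist of those $\lambda\in\Lambda$ for which $\theta(\lambda)$ is in the component of $0$.

For each $\lambda\in\Lambda_0$ there is a unique $\tilde\theta(\lambda)\in M\Omega$ with $\iota^*\tilde\theta(\lambda)=\theta(\lambda)$. If $(n_\lambda)$ is one of the generating relations for $\Lambda_0$, then $\sum n_\lambda\tilde\theta(\lambda)$ lies in $\ell M\Omega\cap\ker\iota^*=\{0\}$. Hence $\tilde\theta$ extends to a homomorphism on $\langle\Lambda_0\rangle$. Let $\tilde g$ be the polynomial on $X$ with coefficient $\hat g(\theta(\lambda))$ at $\tilde\theta(\lambda)$, for $\lambda\in\Lambda_0$, and let $g'=g-\tilde g\circ\iota$. Then
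\[
\tilde g\in\cT_X(d,k),\qquad\norm{\tilde g}_2^2+\norm{g'}_2^2=1.
\]

No frequency of $g'$ is equal or joined to $0$, or to a frequency of $\tilde g\circ\iota$. Together with \eqref{eq:integrals}, this gives
\begin{align*}
\int_Gg\,(w_1\circ\iota)&=\int_X\tilde gw_1,\\
\int_G|g|^2(w_0\circ\iota)&=\int_X|\tilde g|^2w_0+\int_G|g'|^2(w_0\circ\iota).
\end{align*}
As $w_0\geq-\delta$, we deduce that
\[
\Bigl|\int_Gg\,((Uw)\circ\iota)-\int_X\tilde gUw\Bigr|\leq2\delta,\qquad
\int_G|g|^2(w\circ\iota)\geq\int_X|\tilde g|^2w-3\delta.
\]
Since $\norm{\tilde g}_\infty^2\leq M$, there is an absolute constant $C$ for which
\begin{align*}
\Bigl|\int_Gg\,(U\circ\iota)v\Bigr|^2&\leq\Bigl|\int_X\tilde gUw\Bigr|^2+CM\delta,\\
\int_X|\tilde g|^2w&\leq\int_G|g|^2v+CM\delta.
\end{align*}
Applying \eqref{eq:adm} to $\tilde g$, we obtain \eqref{eq:adm} for $g$ and $(v,U\circ\iota)$ with an error of at most $2CM\delta$. If $\delta$ was chosen so that $2CM\delta\leq s(n,\eps)$, the error is absorbed by \eqref{eq:slack}.
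\end{proof}

\begin{corollary}\label{cor:newpair}
For each density $w$ on $G$ and each $n$, there is a function $U$ such that $(w,U)$ is $n$-admissible.
\end{corollary}

\begin{proof}
The unimodular function $e^{i\varphi}$ is non-constant and has positive real part, so it is not a multiple of a character. By Parseval's identity, $\rho=\|e^{i\varphi}\|_\PM<1$. On $G\times K^m$ let $U'(x,z)=\prod_{j=1}^me^{i\varphi(z_j)}$. Then $\norm{U'w}_\PM\leq\rho^m$, so for large $m$ the pair $(w,U')$ is $n$-admissible by Lemma \ref{lem:perturb} (i). Since $w\circ\iota=w$, Proposition \ref{prop:descent} gives the result.
\end{proof}

\section{A restriction algebra in which atoms have small norm}\label{sec:set}

\subsection{Densities on level sets}
For the density $\prod_{j=1}^m(1+b(x)\varphi(z_j))$, the average of the $\varphi(z_j)$ is concentrated near $cb(x)$. To control a restriction norm we need an exact equality on the support. We arrange this in two steps, the first of which reduces to functions with finitely many values.

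\begin{lemma}\label{lem:steps}
{\bf (i)} Let $0<\eta<1$. For every sufficiently large $L$ there is $q\in\A(\T)$ with $\norm{q-z}_\A<\eta$ which is constant on each of the $L$ arcs of measure $(1-\eta)/L$ centred at the $L$th roots of unity.

{\bf (ii)} Let $b$ be a real polynomial and $w$ a density on $G$, and let $\delta>0$. There are a real $\tilde b\in\A(G)$ and a density $\tilde w$ such that
\[
\|\tilde b-b\|_\A<\delta,\qquad\norm{\tilde w-w}_1<\delta,\qquad\supp\tilde w\subset\supp w,
\]
and $\tilde b$ takes finitely many values on $\supp\tilde w$.
\end{lemma}

\begin{proof}
{\bf (i)} Let $u$ be a smooth real $1$-periodic function with $u(y)=y$ for $|y|\leq(1-\eta)/2$. Put
\[
q(e^{2\pi iy})=\exp\bigl(2\pi i(y-u(Ly)/L)\bigr).
\]
This is constant on the arcs, and $\norm{q-z}_\A\leq\exp(2\pi\norm{u}_\A/L)-1$.

{\bf (ii)} In the expansion of $b$, replace each character $\chi$ of infinite order by $q\circ\chi$, and let $\tilde b$ be the real part of the result. Let $O$ be the open set on which all these characters take values in the interiors of the arcs. Then $\tilde b(O)$ is finite. A character of infinite order carries Haar measure to Haar measure, so both $\|\tilde b-b\|_\A$ and the measure of $G\setminus O$ tend to $0$ with $\eta$. We obtain $\tilde w$ by multiplying $w$ by a suitable continuous cut-off function supported in $O$, and normalising.
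\end{proof}

For $|\beta|\leq1/2$ let $P_\beta=1+\beta\varphi$. This is a density on $K$ whose non-trivial Fourier coefficients have modulus at most $1/2$. If $P$ and $P'$ are densities on $K$ whose non-trivial coefficients have modulus at most $3/4$, then telescoping a product shows that, for all $m$,
\begin{equation}\label{eq:tensor}
\|P^{\otimes m}-P'^{\otimes m}\|_\PM
\leq\sup_{j\geq1}j(3/4)^{j-1}\norm{P-P'}_1\leq2\norm{P-P'}_1.
\end{equation}

\begin{lemma}\label{lem:levels}
Let $Y\subset[-1/2,1/2]$ be finite and let $\delta>0$. There are an integer $m$, a real $\psi\in\A(K^m)$ with $\norm{\psi}_\A\leq1+\delta$, and densities $S_\beta$ on $K^m$, for $\beta\in Y$, such that

{\bf (i)} $\psi$ has a constant value $y_\beta$ on $\supp S_\beta$, and $|y_\beta-c\beta|<\delta$; and

{\bf (ii)} $\|S_\beta-P_\beta^{\otimes m}\|_\PM<\delta$.
\end{lemma}

\begin{proof}
Let $\eta=\min(\delta,1)/20$. We first find a real $\varphi'\in\A(K)$ with $\norm{\varphi'-\varphi}_\A<\eta$, and densities $\kappa_1,\dots,\kappa_L$ on $K$, with the following properties:
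\begin{itemize}
\item $\varphi'$ is constant on each $\supp\kappa_l$;
\item $\rho=\sup_{\chi\neq0}|\hat\kappa_1(\chi)|<1$;
\item each $P_\beta$, $\beta\in Y$, is within $5\eta$ in $L^1$ of a convex combination $P'_\beta=\sum_lp_{\beta,l}\kappa_l$ with positive rational weights.
\end{itemize}
If $K$ is finite, take $\varphi'=\varphi$ and let the $\kappa_l$ be uniform on the level sets of $\varphi$. For odd $p$ we let $\kappa_1$ correspond to $\{e^{\pm2\pi i/p}\}$, so that its non-trivial coefficients are $\cos(2\pi j/p)$, $0<j<p$. For $p=2$ we let it correspond to the three non-identity elements, so that $\rho=1/3$.

If $K=\T$, take $\varphi'=\re q$ with $q$ as in Lemma \ref{lem:steps} (i). Let $\kappa_l$ be supported in the $l$th arc, and within $3\eta$ in $L^1$ of the normalised indicator function of the concentric arc of measure $1/L$. The third property holds for large $L$. The second follows from the Riemann--Lebesgue lemma, since each non-trivial coefficient of $\kappa_1$ has modulus less than $1$.

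Now let $m$ be a large common multiple of the denominators of the weights. Let $S_\beta$ be the average of $\kappa_{l_1}\otimes\dots\otimes\kappa_{l_m}$ over all sequences of labels in which each $l$ occurs exactly $p_{\beta,l}m$ times, and let
\[
\psi(z)=\frac1m\sum_{j=1}^m\varphi'(z_j).
\]
On $\supp S_\beta$ this function equals $\int\varphi'P'_\beta$, which is within $6\eta$ of $\int\varphi P_\beta=c\beta$. This proves (i).

Let $(\chi_1,\dots,\chi_m)\in\widehat K^m$ and $J=\{j:\chi_j\neq0\}$. The coefficients of $S_\beta$ and of $(P'_\beta)^{\otimes m}$ at this character are both expectations of
\[
\prod_{j\in J}\hat\kappa_{l_j}(\chi_j).
\]
The labels are drawn without replacement in the first case, and with replacement in the second. Fix $\nu$, independent of $m$, such that $(1-p_{\beta,1}(1-\rho))^\nu<\eta$ for all $\beta\in Y$. If $m$ is large, the joint laws of any $\nu$ labels under the two schemes are within $\eta$ in $\ell^1$.

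If $|J|\leq\nu$, the two coefficients therefore differ by at most $\eta$. If $|J|>\nu$, fix $\nu$ elements of $J$ and let $Z$ be the number of them which receive the label $1$. The product has modulus at most $\rho^Z$, whose expectation is less than $\eta$ with replacement, and hence less than $2\eta$ without. Thus $\|S_\beta-(P'_\beta)^{\otimes m}\|_\PM\leq3\eta$. By \eqref{eq:tensor}, the norm in (ii) is at most $13\eta<\delta$.
\end{proof}

\subsection{The set $E$}
We can now reduce the norm of one atom while keeping finitely many pairs admissible.

\begin{proposition}\label{prop:step}
Let $w$ be a density on $G$, and suppose that $(w,U_n)$ is $n$-admissible for each $n$ in a finite set. Let $a$ be a real atom of order $r$ on $G$. Then there is a density $v$ with $\supp v\subset\supp w$ such that each $(v,U_n)$ is $n$-admissible and
\[
\norm{a}_{\A(\supp v)}\leq16\sqrt r.
\]
\end{proposition}

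\begin{proof}
Let $b=a/(4\sqrt r)$, and let $(w,U_n)$ be $(n,\eps_n)$-admissible. Choose $0<\delta<1/9$ with $4\delta\leq3^{-n-1}s(n,\eps_n)$ for each $n$ under consideration. Take $\tilde b$ and $\tilde w$ from Lemma \ref{lem:steps} (ii). Then $Y=\til b(\supp\tilde w)$ is a finite subset of $[-1/2,1/2]$. Let $L_\beta$, $\beta\in Y$, be the Lagrange interpolation polynomials for $Y$, and choose $0<\eta\leq\delta$ such that
\[
\eta\sum_{\beta\in Y}\|L_\beta\circ\tilde b\|_\A<\delta.
\]
Apply Lemma \ref{lem:levels} to $Y$ with tolerance $\eta$, obtaining $m$, $\psi$, $S_\beta$ and $y_\beta$. The function
\[
f=c\tilde b+\sum_{\beta\in Y}(y_\beta-c\beta)\,L_\beta\circ\tilde b
\]
satisfies $\norm{f-cb}_\A\leq2\delta$, and $f(x)=y_{\tilde b(x)}$ for $x\in\supp\tilde w$.

Consider the following densities on $G\times K^m$:
\[
w^\flat(x,z)=w(x)P_{b(x)}^{\otimes m}(z),\qquad
w^\sharp(x,z)=\tilde w(x)S_{\tilde b(x)}(z).
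\]
The second is understood to be zero for $x\notin\supp\tilde w$. It is continuous, being equal to $\tilde w(x)\sum_\beta L_\beta(\tilde b(x))S_\beta(z)$. Moreover,
\begin{equation}\label{eq:exact}
f(x)=\psi(z)\quad\text{for }(x,z)\in\supp w^\sharp.
\end{equation}

By $m$ applications of Theorem \ref{theo:average}, each $(w^\flat,U_n)$ is $(n,\eps_n)$-admissible. Let $U$ be $1$ or one of the $U_n$. Integrating first in $z$, and using Lemma \ref{lem:levels} (ii) and \eqref{eq:tensor}, we find
\[
\|U(w^\sharp-w^\flat)\|_\PM
\leq\norm{\tilde w-w}_1+\eta+2\|\tilde b-b\|_\infty\leq4\delta.
\]
Hence each $(w^\sharp,U_n)$ is $n$-admissible, by Lemma \ref{lem:perturb} (ii).

Let $\tau$ and $v$ be given by Proposition \ref{prop:descent}, applied to $w^\sharp$. As $U_n\circ\iota=U_n$, each $(v,U_n)$ is $n$-admissible. Since $\iota(\supp v)\subset\supp w^\sharp$, we have $\supp v\subset\supp w$, and \eqref{eq:exact} shows that $f=\psi\circ\tau$ on $\supp v$. Therefore
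\[
c\norm{b}_{\A(\supp v)}\leq\norm{\psi\circ\tau}_\A+2\delta\leq1+3\delta\leq4/3.
\]
As $c\geq1/3$, we get $\norm{b}_{\A(\supp v)}\leq4$.
\end{proof}

\begin{theorem}\label{theo:set}
Every non-empty open subset of $G$ contains a compact set $E$ such that

{\bf (i)} $E$ is not a Helson set; and

{\bf (ii)} $\norm{a}_{\A(E)}\leq32\sqrt r$ for every $r$ and every atom $a$ of order $r$ on $G$.
\end{theorem}

\begin{proof}
Since $\A(G)$ is separable, there is a sequence of pairs $(a_j,r_j)$, with $a_j$ a real atom of order $r_j$, such that for each $r$ the set $\{a_j:r_j=r\}$ is $\norm{\cdot}_\A$-dense in the real atoms of order $r$.

Let $w_0$ be a density supported in the given open set. Suppose that $w_{j-1}$ and $U_1,\dots,U_{j-1}$ have been chosen, with $(w_{j-1},U_n)$ being $n$-admissible for $n<j$. Corollary \ref{cor:newpair} supplies $U_j$ for which $(w_{j-1},U_j)$ is $j$-admissible. Proposition \ref{prop:step} then supplies a density $w_j$ such that $(w_j,U_n)$ is $n$-admissible for $n\leq j$, and
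\[
\supp w_j\subset\supp w_{j-1},\qquad\norm{a_j}_{\A(\supp w_j)}\leq16\sqrt{r_j}.
\]
We let $E=\bigcap_j\supp w_j$.

{\bf (i)} Let $\sigma$ be a weak* cluster point of the measures $w_j\,dx$. It is a probability measure on $E$. Each $U_n$ is continuous and unimodular, so $U_n\sigma$ has total variation $1$, and by \eqref{eq:small} we have $\norm{U_n\sigma}_\PM\leq\sqrt{3/n}$. Thus $E$ is not a Helson set.

{\bf (ii)} By approximation, $\norm{a}_{\A(E)}\leq16\sqrt r$ for all real atoms of order $r$. We apply this to real and imaginary parts.
\end{proof}

\section{Symbolic calculus}\label{sec:calculus}

\subsection{Functions which operate on $\A(E)$}
For a bounded continuous function $F:\R\to\C$ we let
\[
\omega_F(s)=\sup_{y\in\R,\ |u|\leq s}|F(y+u)+F(y-u)-2F(y)|,\qquad
[F]=\int_0^\infty\frac{\omega_F(s)}{s^2}\,ds.
\]
The functions with $[F]<\infty$ form the Besov space $B^1_{\infty,1}(\R)$. It contains every compactly supported function of class $C^{1,\alpha}$, $0<\alpha\leq1$, since for these $\omega_F(s)=O(s^{1+\alpha})$. We have $[F(t\,\cdot)]=|t|[F]$. Also $[e^{i\,\cdot}]\leq4$, as the corresponding modulus is at most $\min(s^2,4)$.

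A second difference of step $ju$, for a positive integer $j$, is a sum of $j^2$ second differences of step $u$. Hence
\begin{equation}\label{eq:modulus}
\omega_F(ts)\leq(1+t)^2\omega_F(s)\quad\text{for }s,t\geq0.
\end{equation}

\begin{proposition}\label{prop:calculus}
Let $E$ be as in Theorem \ref{theo:set}, and let $F\in B^1_{\infty,1}(\R)$. For each real $f\in\A(E)$ we have $F\circ f\in\A(E)$ and
\[
\norm{F\circ f}_{\A(E)}\leq32\norm{F}_\infty+400\,[F]\norm{f}_{\A(E)}.
\]
\end{proposition}

\begin{proof}
By extending $f$ and rescaling $F$, it suffices to prove the bound $32\norm{F}_\infty+400[F]$ when $f\in\A(G)$ is real and $\norm{f}_\A\leq1$. Such an $f$ is a countable convex combination $\sum_jt_jf_j$, where $f_j=\re(\zeta_j\chi_j)$ with $|\zeta_j|\leq1$ and $\chi_j$ a character.

Let $\Phi:[-1,1]^r\to\C$ be affine in each variable. Then
\[
\Phi(f,\dots,f)=\sum_{j_1,\dots,j_r}t_{j_1}\cdots t_{j_r}\Phi(f_{j_1},\dots,f_{j_r}),
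\]
and each $\Phi(f_{j_1},\dots,f_{j_r})$ is $\norm{\Phi}_\infty$ times an atom of order $r$. Thus
\begin{equation}\label{eq:multi}
\norm{\Phi(f,\dots,f)}_{\A(E)}\leq32\sqrt r\,\norm{\Phi}_\infty.
\end{equation}

For $y\in[-1,1]$ let $\xi_1,\xi_2,\dots$ be independent random signs of mean $y$. The Bernstein polynomials
\[
B_n(y)=\mathbb E\,F\Bigl(\frac{\xi_1+\dots+\xi_n}{n}\Bigr)
\]
converge uniformly to $F$ on $[-1,1]$. For $\xi\in\{\pm1\}^{2n}$, with arithmetic mean $\bar\xi$, define
\[
\Phi_n(\xi)=F(\bar\xi)-\mathbb E_eF(\bar\xi+D),\qquad
D=\frac1n\sum_{j=1}^ne_j\frac{\xi_{2j}-\xi_{2j-1}}2,
\]
where the $e_j$ are independent signs of mean zero. The variable $D$ is symmetric and $\mathbb E_eD^2\leq1/n$. So by \eqref{eq:modulus},
\[
|\Phi_n(\xi)|\leq\tfrac12\mathbb E_e\,\omega_F(|D|)
\leq\tfrac12\mathbb E_e(1+\sqrt n|D|)^2\,\omega_F(n^{-1/2})\leq2\omega_F(n^{-1/2}).
\]
The same bound holds for the multi-affine extension of $\Phi_n$ to $[-1,1]^{2n}$.

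For fixed signs $e_j$, the number $\bar\xi+D$ is the mean of $n$ of the $\xi_i$, one from each pair. Therefore
\[
\Phi_n(y,\dots,y)=\mathbb E\,\Phi_n(\xi_1,\dots,\xi_{2n})=B_{2n}(y)-B_n(y).
\]
Now \eqref{eq:multi} gives $\norm{B_1\circ f}_{\A(E)}\leq32\norm{F}_\infty$ and
\[
\norm{B_{2n}\circ f-B_n\circ f}_{\A(E)}\leq64\sqrt{2n}\,\omega_F(n^{-1/2}).
\]
As $\omega_F$ is non-decreasing, integration over the intervals $[2^{-j/2},2^{(1-j)/2}]$ yields
\[
\sum_{j\geq0}2^{j/2}\omega_F(2^{-j/2})\leq(1-2^{-1/2})^{-1}[F]\leq4[F].
\]
Hence $B_{2^j}\circ f$ converges in $\A(E)$, necessarily to $F\circ f$. The estimate follows because $256\sqrt2<400$.
\end{proof}

\subsection{Failure of the dichotomy}\label{ssec:general}
From now on $G$ is an arbitrary locally compact group.

\begin{theorem}\label{theo:main}
There is an absolute constant $C$ such that every non-discrete locally compact group contains a compact set $E$ with the following properties.

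{\bf (i)} $\A(E)\neq\cC(E)$.

{\bf (ii)} Every $F\in B^1_{\infty,1}(\R)$ operates on $\A(E)$, and for real $f\in\A(E)$,
\[
\norm{F\circ f}_{\A(E)}\leq C\bigl(\norm{F}_\infty+[F]\norm{f}_{\A(E)}\bigr).
\]
In particular, every function on an interval with a locally H\"older continuous derivative operates.

{\bf (iii)} $\|e^{if}\|_{\A(E)}\leq C(1+\norm{f}_{\A(E)})$ for all real $f\in\A(E)$.
\end{theorem}

\begin{proof}
For the groups of Section \ref{ssec:groups}, this follows from Theorem \ref{theo:set} and Proposition \ref{prop:calculus}. For the last sentence of (ii), note that on the compact set $f(E)$ such a function agrees with a compactly supported function of some class $C^{1,\alpha}$.

For $\R$, choose $E$ inside the arc $(-1/4,1/4)$ of $\T=\R/\Z$. The restrictions of $\A(\T)$ and $\A(\R)$ to $[-1/4,1/4]$ coincide, with equivalent norms \cite[\S2.7]{rudin}. Thus the same set works in $\R$.

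By Herz's restriction theorem \cite{herz}, for a closed subgroup $H$ of $G$ the restriction map $\A(G)\to\A(H)$ is onto and induces the norm of $\A(H)$. So it remains to show that a non-discrete $G$ has a closed subgroup isomorphic to $\R$ or to a group of Section \ref{ssec:groups}.

Suppose that $G$ has an infinite compact subgroup. Every infinite compact group has an infinite abelian subgroup \cite{zelmanov}, whose closure has an infinite closed metrisable subgroup $H$ \cite[\S2.2]{rudin}. Either $H$ is of kind (a), or $\widehat H$ has bounded exponent. In the latter case $\widehat H$ is a direct sum of cyclic groups of bounded order. It then has $\bigoplus_{\mathbb N}\Z/p\Z$ as a quotient for some prime $p$, so $H$ contains a group of kind (b).

Suppose that $G$ has no infinite compact subgroup. A totally disconnected locally compact group has a compact open subgroup, so the identity component $G_e$ is non-trivial. It has a compact normal subgroup with Lie quotient \cite{montgomeryz}. This subgroup is finite, so $G_e$ is a Lie group. A non-trivial one-parameter subgroup of $G_e$ cannot have compact closure, and is therefore a closed copy of $\R$ by Weil's lemma \cite[(9.1)]{hewittr}.
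\end{proof}

Applying (iii) to $s\re f+t\operatorname{Im}f$ and using Fourier inversion, we see also that $F\circ f\in\A(E)$ for every complex $f\in\A(E)$ and every $F\in C^\infty(\R^2)$. The symbolic calculus has the following consequence for ideals.

\begin{corollary}
Let $E$ be as in Theorem \ref{theo:main}, and let $S\subset E$ be closed. If $f,g\in\A(E)$ vanish on $S$, then $fg$ is a limit in $\A(E)$ of functions vanishing on relative neighbourhoods of $S$.
\end{corollary}

\begin{proof}
By taking real and imaginary parts and polarising, we may assume that $f=g$ is real. Let $F$ be smooth and compactly supported, with $F(y)=y^2$ near $0$, and let $F_\eta(y)=\eta^2F(y/\eta)$. Then $f^2-F_\eta\circ f$ vanishes near $S$. Since $\norm{F_\eta}_\infty+[F_\eta]=O(\eta)$, we have $F_\eta\circ f\to0$ in $\A(E)$ as $\eta\to0$.
\end{proof}

\subsection{The growth of exponentials}
For a compact set $E\subset G$ and $t>0$ we let
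\[
N_E(t)=\sup\bigl\{\|e^{if}\|_{\A(E)}:f\in\A(E)\text{ real},\ \norm{f}_{\A(E)}\leq t\bigr\}.
\]
This is bounded in $t$ if $E$ is a Helson set, and is at most $e^t$ in general. We finish by checking that the order of growth in Theorem \ref{theo:main} (iii) cannot be improved. The lower bound is not new in substance: it is Katznelson's argument with idempotents, as in \cite{katz2}.

\begin{proposition}
If $E$ is not a Helson set, then $N_E(t)\geq t$ for all $t>0$. Hence the sets of Theorem \ref{theo:main} satisfy
\[
t\leq N_E(t)\leq C(1+t).
\]
\end{proposition}

\begin{proof}
For disjoint compact sets $E_+,E_-\subset E$, let $u=1_{E_+}-1_{E_-}$, which lies in $\A(E_+\cup E_-)$ by regularity of $\A(G)$. Let $L$ be its norm there.

Suppose these norms were bounded by some $L_0$. The Hahn decomposition and inner regularity would give $\norm{\mu}\leq L_0\norm{\mu}_{\A(E)^*}$ for all real measures $\mu$ on $E$, and hence the same with $2L_0$ for complex measures. The inclusion $\A(E)\to\cC(E)$ would have an adjoint which is bounded below, and so would be onto. Thus $L$ can be made arbitrarily large.

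Let $0<s<t$. The function $su/L$ has a real extension $f\in\A(E)$ of norm at most $t$. On $E_+\cup E_-$ the imaginary part of $e^{if}$ is $\sin(s/L)u$. Therefore $N_E(t)\geq L|\sin(s/L)|$. We let $L\to\infty$, and then $s\to t$.
\end{proof}

Our argument does not decide whether all Lipschitz functions can operate on the restriction algebra of a non-Helson set, as they do on Pisier's algebra. It also gives no lower bound for the Helson constants of the finite subsets of $E$, which is why it leaves the problem for discrete groups open.

\end{document}
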